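# Every Fuchsian group surjects onto almost all mapping class groups

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let Γ be a finitely generated non-elementary discrete group of isometries of the hyperbolic plane. We prove that for every sufficiently large g there is an epimorphism Γ → Mod(S_g) with torsion-free kernel. In particular, in large genus Mod(S_g) is (2,3)-generated, and even (2,3,7)-generated. For every k ≥ 3 and all large g, it is generated by two conjugate elements of order k. This answers questions of Korkmaz and Margalit in large genus. For k ≥ 7 it suffices that g ≥ 3k².

## 1. Introduction

Let Mod(S_g) be the mapping class group of the closed oriented surface of genus g. Margalit [M, §4] asks: *for which k can Mod(S_g) be generated by two elements of order k?* Korkmaz had asked the same question, and also asked for the smallest such k (see [Y]).

**Previous results.** The subject is surveyed in [APY]. The best results I know of are the following.

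- *Two torsion generators.* Korkmaz [K1] used two elements of order 4g+2. Yıldız [Y] used two of order g for g ≥ 6, and two of order g/gcd(g,j) for g ≥ 3j²+4j+1. For g ≥ 7 he also used one of order g and one whose order is the least divisor of g exceeding 2. In each case some order tends to infinity with g.
- *Generators of fixed order.* Monden [Mo] used three elements of order 3, or four of order 4. Lanier [L] used four of order 5, and three of order k ≥ 6 when g ≥ (k−1)²+1.
- *Involutions.* Three suffice for g ≥ 8 by Korkmaz [K3]. See [GS] for the small genera.

To my knowledge, it was not known that Mod(S_g) has two generators whose orders are bounded independently of g.

**New results.**

**Theorem A.** *Let Γ be a finitely generated non-elementary discrete subgroup of Isom(ℍ²), possibly containing orientation-reversing elements. There is g₀(Γ) such that for every g ≥ g₀(Γ) there is an epimorphism Γ → Mod(S_g) with torsion-free kernel.*

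This is the analogue for mapping class groups of Higman's conjecture on alternating groups, proved by Everitt [E] and extended by Liebeck and Shalev [LS].

**Corollary.** *Each statement below holds for all g that are sufficiently large in terms of the given orders.*

1. *For m ≥ 2 and n ≥ 3, Mod(S_g) is generated by an element of order m and an element of order n.*
2. *For k ≥ 3, Mod(S_g) is generated by two conjugate elements of order k.*
3. *If 1/l+1/m+1/n < 1, then Mod(S_g) = ⟨x,y⟩ with x, y, xy of orders l, m, n.*
4. *Mod(S_g) is generated by three involutions, two of which commute.*

*Proof.* For 1, 3 and 4, apply Theorem A to ℤ/m ∗ ℤ/n, to the (l,m,n) triangle group, and to the (2,3,7) reflection group. For 2, take generators x, y of orders 2, k. The subgroup ⟨y, xyx⟩ has index at most 2, and Mod(S_g) is perfect. ∎

Two involutions generate a dihedral group. So in large genus the smallest k in Korkmaz's question is 3.

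**Theorem B.** *If k ≥ 7 and g ≥ 3k², then Mod(S_g) is generated by two conjugate elements of order k.*

A quadratic bound cannot be avoided. Let k ≥ 5 be prime. An action of ℤ/k with n fixed points and quotient genus h has n ≠ 1 and g = kh+(n−2)(k−1)/2. Thus either g ≡ 1 mod k, or g lies in the semigroup generated by k and (k−1)/2. Neither holds for g = (k²−4k+1)/2.

I do not compute g₀(Γ). Margalit's question remains open in small genus, and for general k > √(g/3).

**Method.** Rajeevsarathy [R] constructs roots of separating Dehn twists in two steps. He first encodes finite cyclic actions by orbifold "data sets". He then inserts twisting, subject to a local compatibility condition that forces the desired relation.

Our construction resembles this scheme. The cyclic group corresponds to PSL₂(p), the twisting annulus corresponds to the orbit of a subsurface, and the desired relations are those of Γ. Our twisting is a form of Thurston's bending, and is close to the label-reading maps of Crisp and Wiest [CW]. We use PSL₂(p) because it acts on surfaces of all large genera, as in Kulkarni's work [Ku].

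## 2. Tools

In §§2–4 surfaces are compact and oriented, and mapping classes fix the boundary pointwise. For a subsurface A, let M(A) be the image of Mod(A) in the ambient mapping class group. The Dehn twist about c is T_c. We use the following published results.

- **(Q1)** In genus at least 3, the mapping class group of a connected surface is perfect and is generated by nonseparating twists [FM, K2].
- **(Q2)** If Z has genus h ≥ 2 and one boundary component, then Mod(Z) is generated by two elements σ, τ [K1]. (Here τ is a Dehn twist and σ is a root of degree 4h+2 of the boundary twist, one of the roots classified in [R].)
- **(Q3)** Fix two distinct boundary points of a connected surface of genus at least 2. Form the graph of isotopy classes of nonseparating arcs joining them. Two classes are adjacent if they have representatives with disjoint interiors and connected complement. This graph is connected [Ha; W, §4].
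- **(Q4)** Every connected Cayley graph of PSL₂(p), p prime, has diameter at most C(log p)^C, with C absolute [He].
- **(Q5)** PSL₂(p) has a presentation of total word length O(log p) [GKKL, Theorem A].
- **(Q6)** A proper subgroup of PSL₂(p) is metabelian or has order at most 60 (Dickson; see [Hu, II.8.27]).

We also use two consequences of the classification of surfaces.

- **(C1)** In a connected surface of genus at least n, any n disjoint pairs of boundary points can be joined by disjoint arcs with connected complement.
- **(C2)** Two systems of disjoint arcs with connected complements and the same paired endpoints differ by a mapping class.

**Lemma 1.** *Let A′ be obtained by attaching a band to a connected surface A of genus at least 3. Let c be a simple closed curve running once through the band, such that the arc c∩A does not separate A. Then M(A) and T_c generate Mod(A′).*

*Proof.* Let K = ⟨M(A), T_c⟩, and let a be the cocore of the band. The stabilizer of a is M(A). So it suffices to show that every vertex of the graph (Q3), for the endpoints of a, lies in the orbit Ka.

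Call a curve *dual* to an arc if it crosses the arc once and their union has connected complement. By (C2), M(A) is transitive on the curves dual to a. Hence K contains the twist about every curve dual to an arc in Ka.

Let a₁ ∈ Ka be adjacent to a₂. Cutting along both arcs leaves a connected surface of positive genus. In it, choose a nonseparating arc a₃ that leaves the first endpoint to the left of both arcs and reaches the second endpoint to the right of both.

For i = 1,2, a regular neighbourhood of aᵢ∪a₃ is an annulus, in which these are spanning arcs differing by one turn. Its core cᵢ is dual to both arcs, and T_{cᵢ}^{±1}(aᵢ) = a₃. Thus a₃ ∈ Ka, and then a₂ ∈ Ka. Now apply (Q3). ∎

**Lemma 2.** *Let Z ⊂ A and C be connected subsurfaces, with genus(Z) ≥ 1 and genus(A) ≥ 3. Suppose that A∩C is a nonempty finite union of arcs in ∂A∩∂C∩∂Z. Then M(A) and M(Z∪C) generate M(A∪C).*

*Proof.* Relative to these arcs, C has a handle decomposition with only 1-handles. So, up to isotopy, we may replace C by disjoint bands attached along the arcs. Close up the core of each band by a nonseparating arc in Z, and apply Lemma 1 to one band at a time. ∎

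An *(n,b)-system* in a connected surface is an ordered family of n one-holed tori and b simple closed curves, pairwise disjoint and with connected complement. Each torus carries a marked nonseparating curve. Any two (n,b)-systems differ by a mapping class. A subsurface of genus at least n+b with one boundary component contains one.

**Lemma 3.** *Let X be connected with b+1 boundary components. Let Z ⊂ int X have one boundary component, and put n = genus(X) − genus(Z). Suppose genus(Z) ≥ max(3, n+b). Then there is an (n,b)-system (U₁,…,U_n; c₁,…,c_b), with marked curves disjoint from Z, such that M(Z), the M(U_j) and the T_{c_j} generate Mod(X).*

*If also genus(Z) ≥ 2(n+b), then Z contains a second (n,b)-system disjoint from this one.*

*Proof.* Attach n+b bands to Z, each with adjacent feet. By (C1), close up their cores to disjoint curves c₁,…,c_{n+b}, using arcs with connected complement in Z.

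For 1 ≤ j ≤ n, join the two sides of band number b+j by a further band. This gives a curve d_j that misses Z and crosses c_{b+j} once. Let U_j be a neighbourhood of c_{b+j}∪d_j, marked by d_j.

After adding a collar, the resulting pair of surfaces is homeomorphic to (X,Z). Lemma 1, applied band by band, gives the generation statement. The last statement holds because cutting Z along n+b arcs lowers its genus by at most n+b. ∎

Let F be the free group on x₁, x₂, x₃, x₄.

**Lemma 4.** *Fix 1 ≠ w ∈ F and b ≥ 0. If X is connected, has b+1 boundary components and has large enough genus, then there is an epimorphism θ: F → Mod(X) such that θ(w) normally generates Mod(X).*

*Proof.* There is a retraction π: F → F₂ = ⟨x₁,x₂⟩ with π(w) ≠ 1. Indeed, view F as F₂∗F₂ and choose z ∈ F₂ commuting with no syllable of w. Send x₃ to z^N x₁ z^{−N} and x₄ to z^N x₂ z^{−N}. For large N this works, by Baumslag's big powers lemma [B]. Replacing xᵢ by xᵢπ(xᵢ)⁻¹ for i = 3,4, we may assume that π kills x₃ and x₄.

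Let Λ ⊂ F₂ be the set of images under π of the terminal segments of w, including the empty one. Put n = |Λ|. Apply Lemma 3 to a subsurface Z of genus equal to genus(X) − n.

Index the tori and marked curves of the first system as U_q and d_q, for q ∈ Λ. To the elements q ∈ x₁Λ∖Λ assign distinct tori U_q ⊂ Z of the second system. Write c′_j ⊂ Z for the b curves of the second system. Define θ as follows, with marked curves sent to marked curves.

- θ(x₁) takes U_q to U_{x₁q} for all q ∈ Λ, and takes each c_j to c′_j.
- θ(x₂) permutes the U_q (q ∈ Λ), taking U_q to U_{x₂q} whenever x₂q ∈ Λ.
- θ(x₃) and θ(x₄) generate M(Z), as (Q2) allows.

Each U_q and each c_j is carried into Z by some power of θ(x₁). So θ is onto by Lemma 3.

Since M(Z) fixes d_q for every q ∈ Λ, reading w from the right gives θ(w)(d₁) = d_{π(w)}. The normal closure of θ(w) therefore contains T_dT_{d′}⁻¹ for one pair of disjoint curves with connected complement, and hence for every such pair. A lantern relation whose lantern has connected complement writes a nonseparating twist as a product of three such elements (compare [LM]). Now use (Q1). ∎

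## 3. Proof of Theorem B

This section is a simple model of the method and is not needed for Theorem A.

Write g = kh+b(k−1) with 0 ≤ b ≤ k−1. Since g ≥ 3k², we have h ≥ 2k+2 ≥ 2b+4.

Take b+1 spheres, each with k holes equally spaced on its equator. Take copies Vᵢ (i ∈ ℤ/k) of a surface of genus h with b+1 boundary components. Glue the j-th boundary component of Vᵢ to the i-th hole of the j-th sphere. The result is S_g, with a rotation r of order k taking Vᵢ to V_{i+1}.

Choose the following subsurfaces equivariantly.

- Zᵢ ⊂ int Vᵢ has genus h−1 and one boundary component, and Qᵢ = Vᵢ∖int Zᵢ.
- Bᵢ is the union of the b+1 equatorial bands from V_{i−1} to Vᵢ.
- Yᵢ = Q_{i−1}∪Bᵢ∪Vᵢ.

Then Y₁ has genus h+b+1 and b+2 boundary components. Since h−1 ≥ 2b+3, Lemma 3 applies to Z₁ ⊂ Y₁ and gives a (b+2,b+1)-system. Some t ∈ M(Y₁) carries this system into Z₁. Hence ⟨M(Z₁), t⟩ = M(Y₁).

Let σᵢ, τᵢ be the generators (Q2) of M(Zᵢ), chosen equivariantly. Put

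f = σ₀ t τ₂ and fᵢ = rⁱ f r⁻ⁱ.

*Step 1: r and f generate Mod(S_g).* The subsurfaces Z₀, Y₁, Z₂, Y₃, Z₄ have disjoint interiors. The supports of f and f₂ overlap only in Z₂, where these maps act as τ₂ and σ₂. So the commutator subgroup of ⟨f,f₂⟩ is that of M(Z₂), which is M(Z₂) by (Q1).

Thus ⟨r,f⟩ contains every M(Zᵢ), hence t, and hence every M(Yᵢ). Start with V₀ and attach Bᵢ∪Vᵢ for i = 1,…,k−1, applying Lemma 2 with Z = Q_{i−1}. The final subsurface is the complement of b+1 discs, so its mapping class group surjects onto Mod(S_g).

*Step 2: r and frf⁻¹ generate Mod(S_g).* Let H be generated by the elements fᵢf_{i+1}⁻¹. It is normalized by r. It lies in ⟨r, frf⁻¹⟩, because f₀f₁⁻¹ = (frf⁻¹)r⁻¹.

Since k ≥ 7, the support of f_{i+4} is disjoint from those of fᵢ and f_{i+1}. The group H contains every fᵢf_j⁻¹. It also contains

fᵢ⁻¹f_{i+1} = (f_{i+4}fᵢ⁻¹)(f_{i+1}f_{i+4}⁻¹),

and hence every fᵢ⁻¹f_j. Conjugating fᵢf_{i+1}⁻¹ by f^{±1} is the same as conjugating it by f^{±1}f_{i+4}^{∓1} ∈ H. So H is normal in ⟨r,f⟩ = Mod(S_g). The quotient is abelian, and hence trivial by (Q1). ∎

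## 4. Finite actions and local generation

Let G be a finite group. In terminology borrowed from [R], a *data set* is a list **s** = (s₁,…,s_m) of nontrivial elements that generate G and have product 1, together with an integer h ≥ 3.

Let V have genus h and one boundary circle. Mark disjoint intervals I₁, I₁′, …, I_m, I_m′ on this circle, in this cyclic order. Take copies V_v of V for v ∈ G. For each v and i, join Iᵢ ⊂ V_v to Iᵢ′ ⊂ V_{vsᵢ} by a band compatible with the orientations. Cap all boundary circles with discs.

The result is a closed surface S on which G acts by left multiplication of indices. The action is faithful on homology, so we regard G as a subgroup of Mod(S). The quotient orbifold has genus h and cone points of orders ord(sᵢ). By Riemann–Hurwitz,

genus(S) = 1 + |G|(h−1) + κ(**s**), where κ(**s**) = (|G|/2) ∑ᵢ (1 − 1/ord(sᵢ)).  (1)

Let R be the graph with vertex set G and one edge for each band. For W ⊂ G, let R[W] be the induced subgraph. Call W *adequate* if:

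- W contains 1 and all the sᵢ;
- R[W] is connected; and
- closed paths in the translates aR[W] (a ∈ G) normally generate π₁(R).

Let X ⊂ S be the union of the V_v (v ∈ W) and all the bands between them.

**Proposition 5.** *Fix G, **s** and an adequate set W. For all large h, the groups M(aX), a ∈ G, generate Mod(S).*

*Proof.* Let K be the group they generate. Fix a spanning tree of R, and let A be the union of all the V_v and the bands of the tree. Every edge of R lies in a translate of R[W]. Adding one vertex at a time and applying Lemma 2 gives M(A) ⊂ K.

A *lift* of a closed edge path λ in R is a simple closed curve c that runs through the pieces and bands as λ prescribes, and for which every V_v∖c is connected. A lift of the constant path at v is a nonseparating curve in V_v. For any lift c, the sets A∖c and aX∖c are connected, because the underlying graphs are connected.

A *move* replaces a subpath of λ lying in some aR[W] by another path in aR[W] with the same endpoints.

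*Claim. Suppose that a move in aR[W] takes λ to λ′, and that h is at least the length of λ′. Then every lift c of λ is carried to a lift of λ′ by an element of M(aX).*

Keep the part of c outside aX. In the bands of aX, draw the strands that λ′ requires. In each V_v with v ∈ aW, join the endpoints as λ′ requires, using (C1). (If λ′ is constant, take any lift.) This gives a lift c′ of λ′.

If λ lies in aR[W], then c and c′ are both nonseparating curves in aX, so they differ by an element of M(aX). Otherwise c∩aX and c′∩aX are arc systems with the same paired endpoints and connected complements, and (C2) applies. This proves the claim.

Since W is adequate, every closed path is obtained from a constant path by finitely many moves. Fix such a sequence for the fundamental cycle of each edge outside the tree. These finitely many sequences do not depend on h. Take h at least the length of every path that occurs in them.

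By the claim, each fundamental cycle has a lift c with T_c ∈ K. This curve runs once through the corresponding band, and the rest of it is a nonseparating arc in A. Lemma 1 now adds these bands to A one at a time. What remains of S is a union of discs, so K = Mod(S). ∎

## 5. Curves on a finite cover of ℍ²/Γ

### 5.1. Reductions

We may assume that Γ is cocompact. Indeed, Γ is the fundamental group of a compact 2-orbifold of negative Euler characteristic. Cap each boundary circle with the quotient of a disc by a large cyclic group. Cap each boundary interval with the quotient of a disc by a large dihedral group. The Euler characteristic stays negative, so the resulting closed orbifold is hyperbolic, and its local groups inject into its fundamental group. Hence Γ maps onto a cocompact group with torsion-free kernel.

**Lemma 6.** *For infinitely many primes p ≡ 1 mod 4, there is an epimorphism η: Γ → PSL₂(p) with torsion-free kernel.*

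*Proof.* View Γ as a subgroup of PGL₂(ℝ) ⊂ PSL₂(ℂ). Choose a finite set T ⊂ Γ∖{1} containing:

- a representative of each conjugacy class of nontrivial torsion elements;
- a nontrivial element of the second derived subgroup; and
- γ, γ², …, γ⁶⁰ for some γ of infinite order.

A matrix (m_{ij}) ∈ SL₂(ℂ) representing an element of T has one of m₁₂, m₂₁, m₁₁−m₂₂ nonzero. Consider the ring generated by the inverses of these nonzero numbers, by √−1, and by the entries of matrices in SL₂(ℂ) representing generators of Γ.

This ring is finitely generated, so it maps to a number field by the Nullstellensatz. Using completely split primes, it maps to 𝔽_p for infinitely many odd p. These primes satisfy p ≡ 1 mod 4. The induced map Γ → PSL₂(p) kills no element of T. So its kernel is torsion-free, and it is onto by (Q6). ∎

From now on p is a large prime as in Lemma 6. Put G = PSL₂(p), N = ker η and Σ = ℍ²/N. The closed surface Σ may be nonorientable. The group G acts on it.

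### 5.2. Small sets

Call a number *small* if it is at most C(log p)^C, where C depends only on Γ. We will enlarge C a bounded number of times. A subset of G is small if its cardinality is small.

Fix a finite symmetric generating set of Γ. Fix an open ball in ℍ² whose translates cover ℍ² and which contains the images of its centre under the generators. The images in Σ of its translates are called *tiles*. A subset of Σ is *small* if it is covered by a small number of tiles. Since tiles are open, a small compact connected set lies in the interior of a small compact connected subsurface.

We need three facts.

**(S1)** *If Y, Y′ ⊂ Σ are small, then {a ∈ G : aY∩Y′ ≠ ∅} is small.* This follows from proper discontinuity of Γ.

**(S2)** *Any two points of Σ are joined by a small path. At any base point, π₁(Σ) is generated by small loops.* This follows from (Q4). If d is the diameter of the Cayley graph of G, then N is generated by its Schreier generators, which are words of length at most 2d+1.

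**(S3)** *If A, A′ ⊂ G are small, then the proportion of u ∈ G for which u(A∖{1})u⁻¹ meets A′ tends to 0 as p → ∞.* Indeed, G is simple and has an element of order p, so every nontrivial conjugacy class has at least p elements. The proportion is therefore at most |A||A′|/p.

### 5.3. Four curves with no symmetry

For large p, the mod 2 intersection form of Σ has rank at least 8. By (S2), there are two families of eight small based loops whose intersection matrix is nonsingular. Let Σ₀ be a small connected subsurface containing them. Its intersection form has rank at least 8, so it contains three disjoint one-holed tori.

Choose nonseparating curves α₁, α₂, α₃, one in each torus. Choose them to avoid the images in Σ of the rotation centres of Γ, and to be transverse to the images of its reflection axes.

The set D₀ = {a : aΣ₀∩Σ₀ ≠ ∅} is small and symmetric, and contains 1. By (S3), choose u ∈ G with

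u ∉ D₀D₀ and u⁻¹(D₀∖{1})u ∩ D₀ = ∅.

Put α₄ = uα₁, α = α₁∪α₂∪α₃∪α₄ and B = Σ₀ ⊔ uΣ₀. Each αᵢ has a *dual curve* in B, which crosses αᵢ once and misses the rest of α. This gives:

(∗) *If a₁B, …, a_nB are pairwise disjoint and lie in a connected subsurface Y ⊂ Σ, then Y∖(a₁α∪…∪a_nα) is connected.*

Let L ⊂ H₁(Σ;𝔽₂) be the 4-dimensional span of the αᵢ. We claim that

aL ≠ L for every a ≠ 1.  (2)

Suppose that aL = L, and let L₀ be the span of α₁, α₂, α₃. By dimension, aL₀∩L₀ contains a nonzero class. This class is represented in aΣ₀ and pairs nontrivially with a dual curve in Σ₀. Hence a ∈ D₀.

Likewise aα₄ ∈ L pairs nontrivially with a dual curve in B, so auΣ₀ meets B. Thus au ∈ D₀ or u⁻¹au ∈ D₀. The first case would give u ∈ D₀D₀. The second forces a = 1. This proves (2).

### 5.4. A loop detected by only one translate

Co-orient the αᵢ, and transport the co-orientations by G. Let Σ° be the complement of all the translates aα, and fix o ∈ Σ°. All paths below have endpoints in Σ° and are transverse to the curves.

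For a path ω and a ∈ G, define ψ_a(ω) ∈ F by writing xᵢ^{±1} each time ω crosses aαᵢ, with the sign of the crossing. This depends only on the homotopy class of ω relative to its endpoints. It is multiplicative under concatenation, and ψ_{aa′}(aω) = ψ_{a′}(ω).

**Proposition 7.** *There are a small connected subsurface Y containing B and o, and a loop ω₀ in Y based at o, such that*

- *ψ₁(π₁(Y,o)) = F;*
- *ψ₁(ω₀) ≠ 1; and*
- *ψ_a(ω₀) = 1 for every a ≠ 1.*

*Proof.* By (S2), there is a small connected subsurface Y₁ containing B and o. The set D₁ = {a : aB∩Y₁ ≠ ∅} is small.

For each a ∈ D₁∖{1}, use (S2) to choose at most eight small loops at o such that no nonzero class in L+aL pairs trivially with all of them. Let Y be a small connected subsurface containing all these loops and all the aY₁ with a ∈ D₁. Put Π = π₁(Y,o). By (∗), ψ_a(Π) = F for every a ∈ D₁.

For a ∈ D₁∖{1}, let F_a = ψ₁(ker(ψ_a|Π)). This is a normal subgroup of F. Suppose that it is trivial. Then ψ₁|Π factors through ψ_a|Π. Abelianize mod 2: on Π, intersection with each αᵢ agrees with intersection with some class in aL. By the choice of the loops, L ⊂ aL. This contradicts (2). Hence F_a is nontrivial, and so its centralizer in F is trivial.

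Start with a loop ω in Y₁ with ψ₁(ω) ≠ 1. It satisfies ψ_a(ω) = 1 for all a ∉ D₁. For each a ∈ D₁∖{1} in turn, choose δ ∈ ker(ψ_a|Π) such that ψ₁(δ) does not commute with ψ₁(ω), and replace ω by [ω,δ]. This step keeps ψ₁(ω) nontrivial, makes ψ_a(ω) trivial, and keeps trivial every value that was already trivial. The final loop is ω₀. ∎

Put w = ψ₁(ω₀) and D = {a ∈ G : aB∩Y ≠ ∅}. The set D is small and contains 1.

## 6. Proof of Theorem A

### 6.1. Data sets for every large genus

Let μ generate 𝔽_p^×. Let y₁ ∈ G be the upper unitriangular matrix with off-diagonal entry 1. Let y₂ be the lower unitriangular matrix with off-diagonal entry μ+μ⁻¹−2. Both have order p. The element y₃ = (y₁y₂)⁻¹ has trace μ+μ⁻¹, so its order in G is (p−1)/2. Let z ∈ G have order (p+1)/2.

Take the presentation (Q5), discarding trivial or repeated generators. Adjoin y₁, y₂, y₃, z and the inverses of all generators. By (Q4), each new generator has a defining relation of small length. We obtain a presentation of G of small total length on a symmetric set J ⊂ G∖{1}.

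Let W consist of 1, J and the values of all initial segments of the relators. Put E = WW⁻¹. This set is small and symmetric, and contains 1. By (S3), after conjugating all these choices by one element of G, we may assume that

EE ∩ D⁻¹D = {1}.  (3)

Now fix one prime p for which all the preceding choices are possible. From here on G, w, W and D are fixed.

Consider the lists **s** formed by concatenating blocks (s,s⁻¹), with every s ∈ J used at least once, and any number of blocks (y₁,y₂,y₃). The set W is adequate for every such list. Indeed, R is the Cayley graph of (G,J) with parallel edges added. Every relator loop and every pair of parallel edges lies in a translate of R[W].

The function κ in (1) is additive under concatenation. Since |G| = p(p²−1)/2, we have

- κ(y₁,y₁⁻¹) = |G| − (p²−1)/2,
- κ(z,z⁻¹) = |G| − p(p−1),
- κ(y₁,y₂,y₃) = 3|G|/2 − (p²−1)/2 − p(p+1)/2.

Suppose that a prime ℓ divides |G| and these three numbers. The first two show that ℓ divides p−1. Since p ≡ 1 mod 4, it divides (p−1)/2. But the third number is −1 modulo (p−1)/2, a contradiction. So the three numbers generate ℤ/|G|.

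We can therefore fix finitely many lists whose values of κ represent all residues modulo |G|. For each list, the subsurface X of §4 has genus at least h, and its number of boundary components does not depend on h. So for all large h, both Lemma 4 and Proposition 5 apply. By (1), for **every** sufficiently large g we obtain an action of G on S = S_g, a subsurface X and an epimorphism θ: F → M(X) such that:

- the groups M(aX), a ∈ G, generate Mod(S); and
- θ(w) normally generates M(X).

Write θ_a(x) = aθ(x)a⁻¹ ∈ M(aX).

### 6.2. Compatibility

The subsurfaces aX and a′X meet exactly when a⁻¹a′ ∈ E. If aB and a′B meet, then a⁻¹a′ ∈ D. So (3) gives three facts.

(i) If a ≠ a′ and aα meets a′α, then aX and a′X are disjoint.

(ii) The subsurfaces aX with a ∈ D are pairwise disjoint.

(iii) For each a ∈ G, the sets aeB with e ∈ E are pairwise disjoint.

### 6.3. Twisting the finite action

For a path ω in Σ, let hol(ω) ∈ Mod(S) be the product, in order, of one factor θ_a(xᵢ)^{±1} for each crossing of a curve aαᵢ.

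This is well defined and homotopy invariant. Indeed, each point of Σ has a disc neighbourhood that meets only those aα that pass through the point. By (i), the corresponding groups M(aX) commute with one another. So for a path in this disc,

hol(ω) = ∏_a θ_a(ψ_a(ω)).  (4)

The right side is homotopy invariant. Subdividing a homotopy into pieces that lie in such discs gives invariance in general.

The function hol is multiplicative, and hol(aω) = a·hol(ω)·a⁻¹.

Fix a lift õ ∈ ℍ² of o. For γ ∈ Γ, let ω_γ be the image in Σ of a path from õ to γõ. Define

ρ(γ) = hol(ω_γ) η(γ).

The path ω_{γγ′} is homotopic to ω_γ followed by η(γ)ω_{γ′}. Hence

ρ(γγ′) = hol(ω_γ) · η(γ) hol(ω_{γ′}) η(γ)⁻¹ · η(γ)η(γ′) = ρ(γ)ρ(γ′).

So ρ: Γ → Mod(S) is a homomorphism.

### 6.4. The kernel is torsion-free

Let γ ≠ 1 have finite order. It is a rotation or a reflection. By the choice of α, it fixes a point of ℍ² that lies over Σ°. Let ζ be the image of a path from õ to this point. Then ω_γ is homotopic to ζ followed by the reverse of η(γ)ζ. Therefore

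ρ(γ) = hol(ζ) η(γ) hol(ζ)⁻¹ ≠ 1.

### 6.5. Surjectivity

Let K = ρ(N) = hol(π₁(Σ,o)).

A loop in Y meets aα only if a ∈ D. By (ii), formula (4) therefore holds for every loop in Y. For δ ∈ π₁(Y,o), Proposition 7 gives

hol(δω₀δ⁻¹) = θ(ψ₁(δ) w ψ₁(δ)⁻¹).

Here ψ₁(δ) ranges over all of F, and θ(w) normally generates θ(F) = M(X). Hence M(X) ⊂ K.

Now let a ∈ G. By equivariance, M(aX) ⊂ hol(π₁(Σ,ao)). By (iii) and (∗), there is a path ζ from o to ao that avoids aeα for every e ∈ E. Every factor of hol(ζ) is then supported on a translate of X disjoint from aX. So hol(ζ) centralizes M(aX), and

M(aX) ⊂ hol(ζ) · hol(π₁(Σ,ao)) · hol(ζ)⁻¹ = K.

The groups M(aX) generate Mod(S), so K = Mod(S). This proves Theorem A. ∎
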